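\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbf H}\newcommand{\G}{\mathbf G}\newcommand{\cN}{\mathcal N}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Closed hyperbolic manifolds and the Borel regulator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Goncharov, the volume of an odd-dimensional hyperbolic manifold is a Borel regulator. We prove the converse for all anisotropic quadratic forms $f$ of signature $(n,1)$ over real number fields, with $n>3$ odd: the $K$-theory classes allowed by $f$ are spanned by closed hyperbolic $n$-manifolds with integral holonomy in $\Spin(f)$.
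\end{abstract}
\maketitle

\section{Introduction}

Goncharov \cite{Gon} showed that the volume of a hyperbolic manifold of odd dimension $n$ is the Borel regulator of a class in $K_n(\overline\Q)\otimes\Q$; see also \cite{Kue}, and \cite{NY} for $n=3$. Little is known about which classes occur. An arithmetic lattice gives a class lying in a piece of $K$-theory of rank one. Emery and Mila \cite{EM} proved that the glueings of Gromov and Piatetski-Shapiro \cite{GPS}, and more generally all pseudo-arithmetic lattices of the first type, have volumes in the rational span of arithmetic covolumes. Lattices that are not pseudo-arithmetic were recently found by Kolpakov \cite{Kol}, but in dimension four, where the volume is given by the Gauss--Bonnet formula.

In this paper we construct closed hyperbolic manifolds that span pieces of $K$-theory of arbitrary rank, in every odd dimension $n>3$. This is Theorem~\ref{thm:main}. It follows from Theorem~\ref{thm:homology}, which represents homology classes of higher rank arithmetic groups by hyperbolic manifolds.

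\subsection{Quadratic forms and regulators}

Throughout, $n>3$, $K\subset\R$ is a number field, and $f$ is a quadratic form over $K$ of signature $(n,1)$. We assume that $f$ is \emph{anisotropic}. By the Hasse--Minkowski theorem this means that $f$ is definite at some real place. Nothing is assumed at the remaining places, and $K$ need not be totally real. Let $\G=\Spin(f)$ and let $\Delta\subset\G(K)$ be a torsion-free arithmetic subgroup. Unless $\G$ is compact at all infinite places $v\ne\mathrm{id}$ (the \emph{admissible} case), $\Delta$ does not act discretely on $\Hy^n$. A \emph{$\Delta$-manifold} is a closed hyperbolic manifold $M=\Gamma\backslash\Hy^n$ with $\Gamma\subset\Delta$. It has a fundamental class $[M]\in H_n(\Delta;\Q)$.

For $n=2m-1$ put $L=K(\sqrt{(-1)^m\det f})$, and let $K_n(L)^-$ be the part of $K_n(L)\otimes\Q$ on which $\mathrm{Gal}(L/K)$ acts by $-1$. Let $\Sigma$ consist of the complex places of $K$ and the real places where $\det f<0$. Each $v\in\Sigma$ gives a regulator $r_v\colon K_n(L)^-\to\R$, and by Borel's theorem \cite{Bor74} these identify $K_n(L)^-\otimes\R$ with $\R^\Sigma$. Goncharov's construction, recalled in Sect.~\ref{sec:reg}, gives a class $\gamma(M)\in K_n(L)^-$ with
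\[
\vol(M)=r_{\mathrm{id}}(\gamma(M)).
\]
The other numbers $\vol_v(M)=r_v(\gamma(M))$ are the volumes of the Galois conjugate representations.

\subsection{Volumes}

\begin{theorem}\label{thm:main}
Let $n>3$ be odd.
\begin{enumerate}
\item The space $K_n(L)^-$ is spanned by the classes $\gamma(M)$ of $\Delta$-manifolds.
\item There is $\varepsilon>0$ with the following property. If $\xi\in K_n(L)^-$ satisfies $r_{\mathrm{id}}(\xi)>0$ and $|r_v(\xi)|\le\varepsilon\, r_{\mathrm{id}}(\xi)$ for all $v\neq\mathrm{id}$, then a positive multiple of $\xi$ is a sum of such classes.
\end{enumerate}
\end{theorem}

Taking $f=(-1)^m e\,x_0^2+x_1^2+\dots+x_n^2$ gives the following.

\begin{cor}
Let $n=2m-1>3$ and $L=K(\sqrt e)$, where $(-1)^me$ is negative and has a positive real conjugate. Then the regulator $r_{\mathrm{id}}$ of any class in $K_n(L)^-$ is a rational linear combination of volumes of closed hyperbolic $n$-manifolds.
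\end{cor}

For $n\equiv3\pmod 4$ this covers the regulators of all of $K_n(L)$, for every non-real number field $L\subset\C$ that is stable under complex conjugation and has a real embedding.

Together with Borel's formula \cite{Bor77} for $\zeta_L(m)$ and $\zeta_K(m)$, the theorem extends Siegel's volume formula, which is the case $|\Sigma|=1$ of the next statement.

\begin{cor}
There are $\Delta$-manifolds $M_1,\dots,M_{|\Sigma|}$ such that
\[
\det\big(\vol_v(M_i)\big)_{v,i}\ \in\ \Q^\times\cdot|d_L/d_K|^{1/2}\,\pi^{m(|\Sigma|-[K:\Q])}\,\frac{\zeta_L(m)}{\zeta_K(m)} .
\]
\end{cor}

\begin{example}
Let $f=-2^{1/(2k)}x_0^2+x_1^2+\dots+x_n^2$ over $K=\Q(2^{1/(2k)})$. Then $|\Sigma|=k$. For $k=1$ this is the classical admissible form. For general $k$ we obtain $k$ closed manifolds with linearly independent classes.
\end{example}

\subsection{Homology}

Let $H=\prod_{v\mid\infty,\,v\ne\mathrm{id}}\G(K_v)$. The closed manifold $Z=\Delta\backslash(\Hy^n\times H)$ is foliated by copies of $\Hy^n$, and Haar measure on $H$ is a transverse invariant measure. Let $W$ be the image of $H_n(Z;\R)$ in $H_n(\Delta;\R)$, and let $c_0\in W$ be the Ruelle--Sullivan class \cite{RS} of the foliation.

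\begin{theorem}\label{thm:homology}
For any $n>3$ there are finitely many $\Delta$-manifolds such that the convex cone spanned by their fundamental classes contains a neighbourhood of $c_0$ in $W$.
\end{theorem}

We cut the leaves of $Z$ into polytopes along rational hyperplanes, selected as in a cut-and-project set \cite{BH}. We then reglue the polytopes one family of hyperplanes at a time, following Agol \cite{Agol} and using Wise's theory \cite{Wise}. This requires that the hyperplanes be closed up beforehand, which we do by induction on the dimension. Closed hypersurfaces only approximate the leaves, and the main work is to recover \emph{exact} glueing equations with positive weights. It is done in Sect.~\ref{sec:closing}, using the fact that right translation by $H$ commutes with motion along the leaves.

The idea of turning an invariant measure into closed objects is that of Bowen \cite{Bow} for free groups and of Kahn and Markovic \cite{KM} for surfaces. Liu and Markovic \cite{LM} proved a homological version for surfaces.

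\subsection{Final remarks}

\subsubsection{} We do not obtain all of the regulators on $K_n(\overline\Q)$. The remaining classes, for instance those of CM fields when $m$ is even, need isotropic forms. Then $Z$ has cusps and our argument does not apply.

\subsubsection{} The groups $\Gamma$ come with equivariant maps $\Hy^n\to H$ whose oscillation on unit balls is as small as we like. So at every place $v\ne\mathrm{id}$ their elements have much smaller translation length than in $\Hy^n$, and the adjoint trace field of $\Gamma$ is $K$. In particular $\Gamma$ is not pseudo-arithmetic if $K$ has a complex place.

\section{Walls, sites and states}

We give $H$ a left-invariant Riemannian metric and put $d=\dim H$.

\subsection{Walls}

Scale $f$ to be integral. For an integral vector $a$ with $f(a)>0$, let $|a|\subset\Hy^n$ be the orthogonal hyperplane. Let $a'$ be the image of $a$ at the other infinite places, and put $h_a(y)=\|y^{-1}a'\|^2$ for $y\in H$, where the norm is Euclidean.

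\begin{lemma}\label{lem:walls}
After passing to a finite index subgroup of $\Delta$, there are finitely many orbits of such vectors (the \emph{walls}), an invariant colouring of them by $1,\dots,q$, and constants $b,D$ with the following properties. Call $a$ \emph{active} at $y$ if $h_a(y)\le b+10$.
\begin{enumerate}
\item Boundedly many walls active at $y$ meet any unit ball.
\item Distinct walls of one colour that are active at $y$ are at distance $\ge1$.
\item For each $y$, every segment of length $D$ is crossed transversally by three walls of one colour with $h_a(y)\le b/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rational hyperplanes are dense and $Z$ is compact. So there are finitely many orbits and a constant $b$ such that, for every $y$, each open unit segment is crossed by a wall with $h_a(y)\le b/2$. For $(x,y)$ in a compact set, an active wall passing near $x$ is bounded at all places. This gives (1).

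Colour $a$ by $f(a)$ and by its class modulo a large integer. If $a_1,a_2$ violate (2), the algebraic integer $f(a_1-a_2)$ is bounded at all places and divisible by that integer. So it vanishes, and $a_1=a_2$ by anisotropy. Finally (3) holds with $D=2q+1$.
\end{proof}

Passing to finite index does not affect our theorems. A \emph{flat} is a nonempty intersection $T=|a_1|\cap\dots\cap|a_e|$ of linearly independent walls, with $e\ge0$. Let $\Delta_T$ be the subgroup fixing each $a_i$. By (1), it acts cocompactly on the set of $(x,y)$ with $x\in T$ and all $a_i$ active at $y$.

\subsection{Systems of sites}

A \emph{system} along $T$ is a $\Delta_T$-set of \emph{sites}, divided into finitely many ranks. Each site has a support in $\Hy^n$ and a set of values.

The sites of rank $0$ are the walls, with support $|a|$ and values $0$ (absent) and $1$ (present). Each higher rank is specified by a flat $T'\supset T$, a colour, and a thickness $\rho\ge1$. Its sites are the walls $a$ of that colour that cross $T'$, with support $|a|\cap T'$. The \emph{zone} of such a site is the set of sites of lower rank within distance $\rho$ of its support. Its values are of three kinds:
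\begin{itemize}
\item $0$, which prescribes that $a$ is absent;
\item $*$, which prescribes that $a$ is present;
\item a \emph{label}, which prescribes the values of all sites in the zone, with $a$ present.
\end{itemize}
The flats, colours and thicknesses form the \emph{shape} of the system. Constants may depend on the shape, but never on the sets of labels.

A \emph{pattern} is an assignment of values to some sites that is closed under prescription. We write $\gen S$ for the pattern generated by a set $S$ of valued sites. A pattern is \emph{generated in} a ball if it has generators whose supports meet that ball. Along $T$ the walls $a_1,\dots,a_e$ are always present.

We will always work near a point $y\in H$, and the sites inactive at $y$ will have value $0$. We disregard them, so that each ball meets boundedly many sites.

\begin{lemma}\label{lem:geom}
For every $R$ there is $R^+$ such that the following hold for patterns generated in $B(x,R)$.
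\begin{enumerate}
\item If two patterns agree on their common sites meeting $B(x,R^+)$, then their union is a pattern and their intersection is generated in $B(x,R^+)$.
\item Let $\ell$ be a label of top rank. Each site of $\gen\ell\smallsetminus\{\ell\}$ meeting $B(x,R)$ lies in the pattern generated by the sites of the zone of $\ell$ that meet $B(x,R^+)$.
\item If moreover $\ell\in\theta$, the nearest point projection to the support of $\ell$ maps each site of $\theta\smallsetminus\gen\ell$ into $B(x,R^+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A chain of prescriptions consists of boundedly many convex sets with bounded gaps, so it is uniformly quasiconvex. Also, a convex set at distance $\ge1$ from another one has bounded projection to it.

In (3), a chain from a generator to the given site never enters the zone, so its projection is bounded. In (2), take the last site of the chain that lies in the zone. The rest of the chain projects near $x$, so this site passes near $x$.

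For (1), let a site $u$ be reached from generators $z$ and $z'$. We show by induction on their ranks that $u$ is reached from a common site near $x$. This is clear if one of $z,z'$ equals $u$, is not a label, or lies in the zone of the other, and also if they are the same site. Otherwise their supports are at distance $\ge1$. Every geodesic between the supports then passes near $x$, and hence so does an intermediate site of one of the two chains. Replace $z$ or $z'$ by that site.
\end{proof}

The same projection argument shows that a valuation of the sites near a flat generates a pattern as soon as it does so on every ball of a fixed large radius.

\subsection{Models}

A model describes approximate probabilities of patterns, given a point of $H$. Let $N$ be large, $0<w\le N^{-4}$ and $s=Nw$. Write $A\approx A'$ if $|A/A'-1|\le 1/N$.

Suppose that for each $x\in T$ and each pattern $\theta$ generated in $B(x,N)$ we are given, equivariantly, a closed set $\Omega_x(\theta)\subset H$ and a positive function $F_x(\theta,\cdot)$ on its $s$-neighbourhood. We omit $x$ when it is fixed. Say that $\theta$ is \emph{legal} if $\Omega(\theta)\ne\emptyset$, and that $y$ is \emph{near} $\theta$ if it is within $s/2$ of $\Omega(\theta)$.

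An \emph{extension} of $\theta$ to a set $X$ of sites is a pattern $\theta'$ generated by $\theta$ and values on $X$. Put $\cN=\theta'\smallsetminus\theta$. The extension is \emph{neutral at $y$} if
\[
\Omega_{x'}(\Theta)\cap B(y,s)=\Omega_{x'}(\Theta\smallsetminus\cN)\cap B(y,s)
\]
whenever $d(x,x')\le N$ and both $\Theta$ and $\Theta\smallsetminus\cN$ are patterns generated in $B(x',N)$.

\begin{definition}
These data are an \emph{$N$-model at scale $w$} if the following hold.
\begin{enumerate}
\item[(M0)] If $y$ is near $\theta$, the nonzero sites of $\theta$ in $B(x,N)$ are active at $y$, and inactive sites affect neither $\Omega$ nor $F$ on $B(y,s)$. Only finitely many values occur for $y$ in a compact set. If a legal pattern gives values to all walls meeting a segment of length $D$ in $B(x,N)$, then two present walls of one colour cross it.
\item[(M1)] If $\theta\subset\theta'$, then $\Omega(\theta')$ lies within $w/N$ of $\Omega(\theta)$. If $d(x,x')\le N$ and $\theta$ is generated in both balls, then $\Omega_x(\theta)$ and $\Omega_{x'}(\theta)$ are at Hausdorff distance $\le w/N$, and $F_x\approx F_{x'}$.
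\item[(M2)] Let $y\in\Omega(\theta)$. On $B(y,s)$ we have $F(\theta,\cdot)\approx F(\theta,y)$, and in the exponential chart $\Omega(\theta)$ lies between two parallel half-spaces at distance $w/N$. (They may contain the whole ball.)
\item[(M3)] $F(\theta\cup\theta',y)F(\theta\cap\theta',y)\approx F(\theta,y)F(\theta',y)$, if all four patterns are generated in $B(x,N)$ and $y$ is near $\theta\cup\theta'$.
\item[(M4)] Let $y$ be near $\theta$ and let $X$ be a set of sites meeting $B(x,N)$. Then $\sum F(\theta',y)\approx F(\theta,y)$. Here the sum may be taken over all extensions to $X$ that $y$ is near, or only over those neutral at $y$.
\end{enumerate}
\end{definition}

\subsection{States}

A \emph{frame} on a ball $B$ centred in $T$ is a Borel map $\alpha\colon B\cap T\to H$. Let $X$ be a set of sites meeting $B$. A \emph{law} on $(X,B)$ is a signed measure $\nu$ on pairs (valuation of $X$, frame on $B$), of finite variation when the frame ranges in a compact set. We write $\nu(\theta,\Psi)$ for the integral of a function $\Psi(\alpha)$ over the pairs with valuation $\theta$, and $\nu(\theta)=\nu(\theta,1)$.

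The law has \emph{error at most $\delta$} with respect to a model if two conditions hold. First, it is carried by pairs with $\theta$ legal and $\alpha$ within $w$ of a constant in $\Omega(\theta)$. Second,
\begin{equation}\label{eq:error}
\Big|\nu(\theta,\Psi)-\int_{\Omega(\theta)}\Psi(y)F(\theta,y)\,dy\Big|\le\delta\,w^dF(\theta,y_0)
\end{equation}
for each $y_0$ near $\theta$ and each $\Psi$ that is bounded by $1$, is $w^{-1}$-Lipschitz for the uniform metric, and vanishes unless $\alpha$ is within $w$ of $y_0$. In the integral, $y$ stands for the constant frame.

By (M1) and (M4), the marginals of such a law have error $O(\delta+1/N)$. By a partition of unity, \eqref{eq:error} holds with $O(\delta)$ at every scale between $w$ and $s/4$. For small $\delta$ it also follows that $\nu(\theta)$ is within a factor $2$ of $\int_{\Omega(\theta)}F$. Thus $\nu$ is \emph{positive} once the frame is forgotten.

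A \emph{state} of radius $N$ is an equivariant family of laws, one for each ball $B$ of radius $\le N$ centred in $T$, on all the sites meeting $B$, and compatible with inclusions of balls. It is \emph{$N$-good} if its laws have error at most $1/N$ for some $N$-model. This condition becomes stronger as $N$ grows.

\section{Closing up a state}\label{sec:closing}

The goal of this section is to prove Theorem~\ref{thm:closing}.

\subsection{Periodic configurations}

A \emph{periodic configuration} along $T$ consists of a subgroup $\Gamma\subset\Delta_T$ acting freely, properly and cocompactly on $T$, an invariant valuation $\omega$ of the sites within distance $N$ of $T$, and an equivariant Borel map $\varphi\colon T\to H$. Given finitely many of these, with positive weights, we consider all their translates, indexed by the cosets in $\Delta_T/\Gamma$. A translate is denoted $\ell=(\omega_\ell,\varphi_\ell)$, and its weight $\mu(\ell)$.

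\begin{theorem}\label{thm:closing}
For each shape and each $N$ there are $N_0$ and $C$ with the following property. Let $\sigma$ be an $N'$-good state along $T$ at scale $w$, with $N'\ge N_0$. Then there are finitely many weighted periodic configurations such that, for each $x\in T$ and each valuation $\theta$ of some sites meeting $B(x,N)$:
\begin{enumerate}
\item $\sum_{\omega_\ell\supset\theta}\mu(\ell)=\sigma(\theta)$.
\item If $\omega_\ell\supset\theta$, then $\varphi_\ell(B(x,N)\cap T)$ has diameter $\le Cw$ and lies within $Cw$ of $\Omega_x(\theta)$.
\item Let $Cw\le r\le N'w/100$. If $\psi$ is bounded by $1$, $r^{-1}$-Lipschitz and supported in $B(y,3r)$, with $y$ near $\theta$, then
\[
\Big|\sum_{\omega_\ell\supset\theta}\mu(\ell)\,\psi(\varphi_\ell(x))-\int_{\Omega(\theta)}\psi\,F(\theta,\cdot)\Big|\le \frac{r^d}{N}F(\theta,y).
\]
\end{enumerate}
\end{theorem}

The proof is by induction on $\dim T$. If $T$ is a point, there are finitely many legal valuations $\theta$ of the ball, and it suffices to approximate each measure $F(\theta,y)\,dy$ on $\Omega(\theta)$ by an atomic measure of mass $\sigma(\theta)$.

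From now on $\dim T\ge1$ and the theorem is known in lower dimensions. The inductive step rests on the following.

\begin{prop}\label{prop:rank}
Fix a shape, and add to it a top rank given by $T$, a colour and a thickness. For every $N$ there are $N'$ and $C$ with the following property. For every $N'$-good state $\sigma'$ at scale $w'$, one can choose the new labels and an $N$-good state $\sigma$ of the enlarged system, at a scale $w\le Cw'$, so that:
\begin{enumerate}
\item the marginal of $\sigma$ on the old sites and the frame is $\sigma'$, and old patterns keep their function $F$;
\item no legal pattern has two new sites of value $*$ within distance $D$;
\item the new labels $\ell$ are the translates of finitely many periodic configurations along the flats $|a|\cap T$, the maps $\varphi_\ell$ vary by at most $w$ on balls of radius $N$, and $\Omega_x(\theta)\subset B(\varphi_\ell(x),Cw')$ if $\ell\in\theta$.
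\end{enumerate}
\end{prop}

Here $\varphi_\ell$ is extended to $T$ by nearest point projection. We construct an $R$-model for the enlarged system, for any prescribed $R$, in Sect.~\ref{sec:model}--\ref{sec:axioms}. The state is built in Sect.~\ref{sec:state}, where $R$ is chosen in terms of $N$.

\subsection{The new model}\label{sec:model}

Primes refer to the old model, and ``label'' now means a label of the new rank $j$. Choose radii $R=R_j\ll R_{j-1}\ll\dots\ll R_0\ll t_0$. Then choose the following, in this order, each in terms of all previous choices:
\begin{itemize}
\item small numbers $\varepsilon\gg\eta$;
\item up to the length scale $r$, a smooth radial probability density $k$ on the Lie algebra of $H$, positive exactly on the open ball of radius $2r$, with mass $\ge1-\eta$ in the ball of radius $r/30$;
\item a small ratio $w/r$, and $s=Rw$;
\item a large radius $\Lambda$, and then a much larger $N''$;
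\item a small ratio $w'/w$, and a large $N'$.
\end{itemize}
Thus $w'\ll w\ll s\ll r\ll s'$. The symbols $o(1)$ and $o(w)$ refer to the choices from $\Lambda$ onwards. On balls of radius $100r$ the geometry of $H$ is Euclidean up to $o(w)$.

Finitely many $\Delta_T$-orbits of walls $a$ of the given colour can be present and cross $T$. For each one, restrict $\sigma'$ to $|a|\cap T$ and to the event that $a$ is present, and apply Theorem~\ref{thm:closing} with parameter $N''$. The resulting translates $\ell$ are the labels. Each prescribes $\omega_\ell$ on its zone.

For a pattern $\theta$, let $\theta(x,t)$ be generated by the old sites of $\theta$ that meet $B(x,t)$. Put
\[
G_x(\theta)=\big\{y:\ d\big(y,\Omega'_x(\theta(x,t))\big)\le 10rt/\Lambda\ \text{ for all } t_0\le t\le\Lambda\big\}.
\]
So an old constraint is felt from far away, and it tightens slowly as we approach it.

A \emph{test} is a point $x'\in T$ together with a set $S$ of valued sites, containing a label, whose sites of rank $i$ meet $B(x',R_i)$. The test is \emph{passed} if:
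\begin{enumerate}
\item[(a)] $\Omega'_{x'}(\gen S(x',2\Lambda))$ comes within $5r$ of $\varphi_\ell(x')$ for some label $\ell\in S$;
\item[(b)] some point of $G_{x'}(\gen S)$ is within $0.9r$ of $\varphi_\ell(x')$ for all labels $\ell\in S$.
\end{enumerate}
A pattern $\theta$ generated in $B(x,R)$ is declared legal if $\theta(x,t_0)$ is legal in the old model, all tests contained in $\theta$ are passed, and no two new sites of value $*$ are within distance $D$. This does not depend on $x$ and passes to subpatterns. By Theorem~\ref{thm:closing}(2) and Lemma~\ref{lem:geom}(2), each $\gen\ell$ is legal.

For legal $\theta$, let $\Omega_x(\theta)$ be the union of the closed balls of radius $r/100$ contained in
\begin{equation}\label{eq:omega}
G_x(\theta)\cap\bigcap_{\ell\in\theta}B(\varphi_\ell(x),r).
\end{equation}

Suppose $\theta$ contains a label $\ell$. By (a), (M1) and (M2), the sets $\Omega'(\theta(x,t))$ are nested half-spaces, up to $o(w)$, on a ball of radius $s'/2$ around $\varphi_\ell(x)$. Those whose boundary comes within $20r$ are therefore parallel up to an angle $O(r/s')$. Hence $G_x(\theta)$ is a half-space on $B(\varphi_\ell(x),3r)$, up to $o(w)$.

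Moving $x$ by a bounded amount shifts $t$ by a bounded amount, and by (a) the conditions with $t$ close to $\Lambda$ are void on this ball. So this half-space moves by $o(w)$.

Choose equivariantly a half-space $P_x(\ell)\ni0$ of the Lie algebra that represents $G_x(\gen\ell)$ in the chart at $\varphi_\ell(x)$. Let $u\mapsto u^*$ be the reflection in its boundary. For $y=\varphi_\ell(x)\exp u$ with $|u|\le 3r$ put $k_\ell(y)=k(u)+k(u^*)$, and put $k_\ell=0$ elsewhere. If $\theta$ has $e$ new sites of value $*$, define
\begin{equation}\label{eq:F}
F_x(\theta,y)=\varepsilon^{e}\,F'(\theta(x,t_0),y)\prod_{\ell\in\theta}\frac{(1-\varepsilon)\,\mu(\ell)\,k_\ell(y)}{F'(\gen\ell(x,t_0),y)} .
\end{equation}

\subsection{The axioms}\label{sec:axioms}

Axiom (M0) is inherited. If $\theta$ has no label, $\Omega(\theta)$ is within $o(w)$ of $\Omega'(\theta(x,t_0))$. Otherwise \eqref{eq:omega} is convex up to $o(w)$, and by (b) it contains a ball of radius $r/25$. On such convex sets, rounding by balls of radius $r/100$ is monotone and uniformly continuous, and the result has boundary curvature at most $100/r$. This gives the statements about $\Omega$ in (M1) and (M2).

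By Lemma~\ref{lem:geom}(1), the patterns generated by two distinct sites of $B(x,R)$ intersect in an old pattern generated in $B(x,R^+)$. So the old (M3) shows that \eqref{eq:F} satisfies (M3), and that it changes by a factor $1+o(1)$ when $B(x,t_0)$ is enlarged by a bounded amount. The statements about $F$ in (M1) and (M2) follow.

It remains to prove (M4). We first sum over the labels of one site. Let $\zeta$ be a valuation of the sites of its zone that meet $B(x,(3\Lambda)^+)$. It determines $G_x(\gen\ell)$ for $\ell\supset\zeta$. By Theorem~\ref{thm:closing}(3),
\begin{equation}\label{eq:sum}
\sum_{\ell\supset\zeta}\mu(\ell)k_\ell(y)
\end{equation}
is always $O(F'(\zeta,y))$.

Suppose that $\Omega'(\zeta)$ and $G_x(\gen\ell)$ agree on $B(y,5r)$ with one half-space $P$, up to $o(w)$, and that $y$ is within $2s$ of $P$. Then \eqref{eq:sum} equals $(1+o(1))F'(\zeta,y)$, because
\[
\int_P\big(k(y-u)+k(y^*-u)\big)\,du=1 .
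\]
Moreover, all but a proportion $O(\eta)$ of the sum comes from labels with $d(\varphi_\ell(x),y)\le r/20$. We call these labels \emph{central}. The supposition holds when $\zeta$ arises from an extension, neutral at $y$, of an old pattern generated in $B(x,t_0^+)$ whose set $\Omega'$ comes within $s$ of $y$. By the old (M4), the other extensions have total proportion $o(1)$. Hence
\begin{equation}\label{eq:sum2}
\sum_{\ell\supset\zeta_0}\mu(\ell)k_\ell(y)=(1+o(1))F'(\zeta_0,y)
\end{equation}
for every valuation $\zeta_0$ of zone sites in $B(x,t_0^+)$ with $d(y,\Omega'(\zeta_0))\le s$.

Now let $y$ be near $\theta$. Extend $\theta(x,t_0)$ to the old sites of $X$ and to the walls underlying its new sites, using the old (M4). Then treat the boundedly many new sites with present walls in turn. The value $*$ contributes a proportion $\varepsilon$. For a label $\ell$ with zone valuation $\zeta$, the old (M3) gives
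\[
\frac{F(\theta\cup\gen\ell,y)}{F(\theta,y)}=(1-\varepsilon+o(1))\,\frac{F'(\theta(x,t_0)\cup\gen\zeta,y)}{F'(\theta(x,t_0),y)}\cdot\frac{\mu(\ell)k_\ell(y)}{F'(\zeta,y)} .
\]
Taking $\zeta$ on $B(x,t_0^+)$ and using \eqref{eq:sum2} gives the upper bound in (M4). For the lower bound take $\zeta$ on $B(x,(3\Lambda)^+)$, and keep only neutral old extensions and central labels. This retains a proportion $1-O(\varepsilon)$. The next lemma completes the proof of (M4).

\begin{lemma}
An extension made of neutral old extensions and central labels is neutral at $y$.
\end{lemma}

\begin{proof}
Let $\cN$ be the set of added sites. Let $\Theta$ and $\Theta_0=\Theta\smallsetminus\cN$ be as in the definition of neutrality. Let $\Theta'\subset\Theta$ be generated in $B(x',R_0)$, where $d(x,x')$ is bounded in terms of $R_0$. By Lemma~\ref{lem:geom}, the sites of $\Theta_0$ prescribed from $\Theta'\cap\cN$ are generated well inside $B(x',t_0)$. Removing the neutral old extensions in reverse order, we get
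\begin{equation}\label{eq:neutral}
\Omega'_{x'}(\Theta'(x',t))=\Omega'_{x'}\big((\Theta'\smallsetminus\cN)(x',t)\big)\quad\text{on }B(y,s')
\end{equation}
for $t_0\le t\le2\Lambda$. The balls attached to central labels contain $B(y,r/2)$. So the sets \eqref{eq:omega} for $\Theta$ and $\Theta_0$ agree on $B(y,r/2)$. Legality passes to subpatterns, so it remains to show that $\Theta$ passes every test $(S,x')$ when $\Omega(\Theta_0)$ meets $B(y,s)$.

We may assume that $S$ meets $\cN$ and is not contained in any $\gen\ell$ with $\ell\in S$. Then $d(x,x')$ is bounded in terms of $R_0$, by Lemma~\ref{lem:geom}(3). If all labels of $S$ lie in $\cN$, then $\gen S\smallsetminus\cN$ is a subpattern of $\Theta_0$ without labels. Its old set $\Omega'$ comes within $2s$ of $y$, so \eqref{eq:neutral} gives (a) and (b).

Otherwise $S$ contains a label of $\Theta_0$. Let $z\in S\cap\cN$ have rank $i$. By Lemma~\ref{lem:geom}(3), $d(x,x')$ is bounded in terms of $R_i$. By Lemma~\ref{lem:geom}(1), $\gen z\cap\Theta_0$ is generated by sites of rank $<i$ meeting $B(x',R_{i-1})$. Hence $\gen S\smallsetminus\cN$ is generated by a test $(S_0,x')$ in $\Theta_0$, which is passed. Condition (a) for $S$ now follows from \eqref{eq:neutral}.

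For (b), normalize $r=1$. Let $p\in G_{x'}(\gen{S_0})$ minimize the largest distance $t\le0.9$ to the points $\varphi_\ell(x')$, $\ell\in S_0$. Up to errors $O(s)$, this set is a half-space containing $y$, and $y$ is within $1$ of those points. Strong convexity of the squared distance gives $d(y,p)^2\le1-t^2$, up to an error that is small with $s$. If $t\ge0.6$, then $p$ is within $0.86$ of $\varphi_\ell(x')$ for the central labels too. If $t<0.6$, move $p$ a fifth of the way to $y$; then all the distances are at most $0.86$.
\end{proof}

\subsection{The new state}\label{sec:state}

We now build exactly compatible laws close to the model. We start with one new site and its zone.

For a half-space $P\ni0$, round $P\cap B(0,r)$ by balls of radius $r/100$, and give the resulting convex body the probability density proportional to $k(u)+k(u^*)$. Let $\tau_P$ be the Brenier map from the uniform measure on the unit ball to this measure. These bodies and densities form a compact family. The maps $\tau_P$ are uniformly H\"older \cite{Caf}, so by uniqueness they depend continuously on $P$ in the uniform norm.

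For $u$ uniform in the unit ball, consider the frame
\[
\alpha(x)=\varphi_\ell(x)\exp\big(\tau_{P_x(\ell)}(u)\big).
\]
It varies by $o(w)$ on balls of radius $R$. Give the label $\ell$ the mass $(1-\varepsilon)\mu(\ell)$ and this random frame. On a ball $B$ meeting the support, give the value $*$ whatever remains of $\sigma'$, restricted to the zone sites in $B$ and to the event that the wall is present. Give the value $0$ the rest of $\sigma'$.

These laws are equivariant, compatible with inclusions, and have marginal $\sigma'$. By \eqref{eq:sum2}, the labels account for a proportion $1-\varepsilon+O(\eta)$ of $\sigma'$, in the sense of \eqref{eq:error}. Since $\eta\ll\varepsilon/R$, all these laws have error $O(1/R)$. Thus the value $*$ absorbs the discrepancy between the frames.

The remaining sites are added by inclusion--exclusion, as in Hoeffding's decomposition.

\begin{lemma}\label{lem:complete}
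Let $X_0\cup\{z_1,\dots,z_e\}$ be sites meeting a ball $B$. Assume that, given a legal valuation $\theta_0$ of $X_0$, the extensions to the different $z_i$ add disjoint sets of sites. For $I\subsetneq\{1,\dots,e\}$ let $\nu_I$ be compatible laws on $X_0\cup\{z_i:i\in I\}$, of error $\le\delta$. Then there is a canonical law on all the sites with these marginals and error $O_e(\delta+1/R)$.
\end{lemma}

\begin{proof}
Let $\pi$ be the law with constant frames and density $F(\theta,y)$ on $\Omega(\theta)$, and let $\pi_I$ be its marginals. Given $(\theta_0,\alpha)$, draw $y$ from a smooth radial bump of radius $w$ around the value of $\alpha$ at the centre of $B$. Then draw independently, for each $i$, an extension of $\theta_0$ to $z_i$ that is neutral at $y$, with probability proportional to $F(\cdot,y)$. Let $\kappa_J$ be the resulting kernel for the sites $z_i$, $i\in J$. Put
\[
\nu=\pi+\sum_{I\subsetneq\{1,\dots,e\}}(-1)^{e-|I|+1}(\nu_I-\pi_I)\,\kappa_{I^c}.
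\]
When $z_i$ is summed out, the terms $I$ and $I\cup\{i\}$ cancel in pairs, and the prescribed marginal remains. By neutrality, every pattern $\theta$ that occurs is legal, with frame close to $\Omega(\theta)$.

Let $\theta_I$ be the restriction of $\theta$ to the sites of $\nu_I$. By (M3) and (M4), $\kappa_{I^c}$ is bounded by $O_e(F(\theta)/F(\theta_I))$, and its Lipschitz constant in $\alpha$ is at most $O(1/w)$ times this bound. Since $\nu_I$ and $\pi_I$ both have error $O(\delta+1/R)$, the estimate follows.
\end{proof}

In one application, the distance from the frames to $\Omega$ grows by $O(w/R)$. It is $o(w)$ at the start, so it stays below $w$ in the boundedly many applications that follow.

\emph{One new site and all old sites.} Fix a new site $z$. We add the old sites outside its zone, one rank at a time. Suppose we have compatible laws, with old marginal $\sigma'$, on $z$, its zone and the sites of rank $<i$, in balls of some large radius.

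Let $U$ be a nonempty set of sites of rank $i$, outside the zone, meeting a ball of a smaller radius. Their projections to the support of $z$ form a bounded set. Centre a ball $B_U$ at its circumcentre. Let the radius decrease so fast with $|U|$ that $B_U\subset B_{U'}$ for $U'\subsetneq U$.

By induction on $|U|$, apply Lemma~\ref{lem:complete} to the sites of $\{z\}\cup U$. The set $X_0$ consists of the zone sites and the sites of rank $<i$ that meet $B_U$. The marginals omitting $z$ come from $\sigma'$, and the others were constructed before. If the radii are large enough, the disjointness hypothesis holds by Lemma~\ref{lem:geom}(1),(2). Indeed, two of these sites overlap only in sites generated by $X_0$, and a site of $U$ prescribed from $z$ is already prescribed from $X_0$. Taking for $U$ all such sites in a ball gives the laws for rank $\le i$.

\emph{Several new sites.} Let $A$ be a set of at least two new sites meeting a ball of radius $N$. Their supports are at distance $\ge1$. Centre a ball at the circumcentre of their common perpendiculars, with radius decreasing fast in $|A|$. By induction on $|A|$, apply Lemma~\ref{lem:complete} to the sites of $A$, with $X_0$ all old sites meeting this ball. The law of $\sigma$ on a ball $B$ is the marginal of the law obtained from the set of new sites meeting $B$.

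In both steps we use the sites that are active for the frame. Sites close to being inactive have value $0$, so the precise choice is immaterial. The radii and the number of inductive steps depend only on $N$ and the shape. For $R$ large, all the balls fit in the model and the final error is below $1/N$. This proves Proposition~\ref{prop:rank}. \qed

\subsection{Glueing}

We use two results of Wise \cite{Wise}. First, a hyperbolic group with a quasiconvex hierarchy is virtually special. The second follows from the malnormal special quotient theorem (see also \cite{AGM}). Let $\Gamma$ be hyperbolic and virtually special, and let $\{\Gamma_i\}$ be a finite malnormal family of quasiconvex subgroups. Then there are finite index subgroups $\dot\Gamma_i\subset\Gamma_i$ such that, for any finite index normal subgroups $N_i\lhd\Gamma_i$ inside $\dot\Gamma_i$, some finite index normal subgroup of $\Gamma$ meets each $\Gamma_i$ exactly in $N_i$.

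\begin{proof}[Proof of Theorem~\ref{thm:closing}]
Apply Proposition~\ref{prop:rank} to the colours $1,\dots,q$ in turn, with thickness $N+2D+1$. The shapes are fixed in advance, so the constants can be chosen backwards, starting from the last colour. By (M0) and Proposition~\ref{prop:rank}(2), the walls carrying new labels cut $T$ into chambers of diameter $\le D$.

A \emph{tile} is such a chamber, together with the labels of the walls meeting it and the values of the original sites within distance $N+1$. There are finitely many $\Delta_T$-orbits of tiles, and their stabilizers are trivial. The final state gives each tile a weight $\ge0$.

Let $\ell$ be a label and $x$ a generic point of its support. The tiles that carry $\ell$ and contain $x$ have the same total weight on the two sides of the support, namely the mass of $\ell$. These glueing equations have integer coefficients. So the weights are a positive combination of nonnegative integer solutions. We claim that a multiple of any integer solution assembles into closed manifolds.

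We argue by downward induction on $j$. At stage $j$ the tiles are assembled into compact manifolds $\Gamma\backslash P$. Here $P\subset T$ is convex and bounded by labelled walls of colours $\le j$, and $\Gamma\subset\Delta_T$ has a quasiconvex hierarchy. A facet lying in several labelled walls is given the least of their colours.

Let $E$ be a facet of colour $j$, with label $\ell$. It is a cell of the arrangement of earlier labelled walls that $\ell$ prescribes on its support. The stabilizer of $(\ell,E)$ in $\Delta_T$ acts properly and cocompactly on $E$, so it contains the stabilizer of $E$ in $\Gamma$ with finite index. For each orbit of pairs $(\ell,E)$, the glueing equations say that these indices have the same sum on both sides.

Distinct facets of colour $j$ are disjoint and convex, so their stabilizers form a malnormal quasiconvex family. By Wise's results we may pass to finite covers in which all the facets in the orbit of $(\ell,E)$ have the same normal subgroup of its stabilizer as their group. Take copies so that all covering degrees agree, and glue these facets in pairs by elements of $\Delta_T$. The label $\ell$ prescribes all earlier walls meeting $E$, together with their labels. So these walls continue straight across $E$, and the new manifolds have convex boundary. Their hierarchy has one more step. At stage $0$ there is no boundary left, and the claim is proved.

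The values of the original sites also match across facets, so they form periodic valuations. Each tile occurs with exactly its weight, which gives (1). On each tile put $\varphi=\varphi_\ell$, for an equivariantly chosen label $\ell$ of the tile. Adjacent tiles share a label, so Proposition~\ref{prop:rank}(3) gives (2).

For (3), split the event $\theta$ according to the valuation $\theta'$ of all sites in a ball containing the tile at $x$ and its data. On $\theta'$, the frame is within $O(w)$ of $\varphi(x)$. By \eqref{eq:error} and (M4) for the final state, replacing $\psi(\varphi(x))$ by $\psi(\alpha(x))$ changes the sum by $O(w/r)\,r^dF(\theta,y)$. The result is $\sigma(\theta,\psi(\alpha(x)))$, to which \eqref{eq:error} applies for the original state. Enlarging $C$ gives (3).
\end{proof}

\section{Homology and volumes}

We now produce good states on $T=\Hy^n$, with only the walls as sites, in all homology classes close to $c_0$.

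\subsection{The state of the foliation}\label{sec:base}

Fix $N$ and a small $\eta$. Let $p\colon[0,\infty)\to[0,1)$ be smooth, equal to $1-\eta$ on $[0,b+2]$, at most $\eta$ beyond $b+5$, and positive exactly on $[0,b+9)$. Let $F(\theta,y)$ be the probability of $\theta$ when the walls $a$ are present independently with probabilities $p(h_a(y))$.

Let $\chi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
\[
E_\theta=\sum_{a}\chi(h_a-b-6)+\sum_{\{a_1,a_2\}}\chi(b+1-h_{a_1}-h_{a_2}).
\]
The first sum is over the walls present in $\theta$. The second is over the pairs of absent walls of one colour within distance $D$. Locally in $H$, and up to $\Delta$, only finitely many functions $E_\theta$ arise from balls of radius $N$. Choose a common regular value $t\in(0,1)$ and put $\Omega(\theta)=\{E_\theta\le t\}$.

For $\eta$ and then $w$ small, this is an $N$-model. Axiom (M0) follows from Lemma~\ref{lem:walls}(3), and (M2) from the smoothness of the boundaries. Axioms (M1) and (M3) hold exactly. Call a value \emph{rare} at $y$ if the wall is absent with $h_a(y)\le b+2$, or present with $h_a(y)\ge b+5$. An extension without rare values is neutral, which gives (M4).

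Give the constant frames the Haar measure. Given $y$, the number $E_\theta(y)$ depends only on the rare values of $\theta$, and it increases with them. For a finite set $U$ of walls, give the event that all of them take their rare value its independent probability if these values have $E(y)\le t$, and mass $0$ otherwise. Let the walls with no rare value stay independent.

By inclusion--exclusion this defines compatible measures of total mass one. They vanish on the valuations with $E_\theta(y)>t$, and are $(1+O_N(\eta))F(\theta,y)$ on the others. So we have an $N$-good state $\sigma_0$.

\subsection{The class of a state}

Let $Y$ be the symmetric space of $H$. Consider an equivariant rule that uses the data in a ball around $x$ to produce the germ at $x$ of a smooth map $\Hy^n\to Y$, at bounded distance from the frame. Integrating the graphs of these maps against a state gives a closed $\Delta$-invariant $n$-current on $\Hy^n\times Y$. Hence we get a class $[\sigma]\in H_n(\Delta;\R)$, linear in $\sigma$. By geodesic homotopy it does not depend on the rule.

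One rule takes a smoothly weighted centre of mass of the frame. It shows that $[\sigma_0]=c_0$.

For legal patterns there is another rule, which uses only the walls. Every point is within $D$ of $n+1$ linearly independent present walls. Attach equivariantly a point of $Y$ to each such tuple, and take a smoothly weighted centre of mass. With this rule, Theorem~\ref{thm:closing}(1) gives the following.

\begin{prop}\label{prop:class}
For $N$ large, the class of an $N$-good state for the model of Sect.~\ref{sec:base} is a positive linear combination of fundamental classes of $\Delta$-manifolds. \qed
\end{prop}

\subsection{Perturbations}

The next lemma is a linear form of the fragmentation argument of Mather and Thurston \cite{Thu}.

\begin{lemma}\label{lem:frag}
For any $c\in W$, $R$ and $\delta>0$ there is a state of radius $R$ without sites whose class is $c$ and whose frames have image of diameter $\le\delta$.
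\end{lemma}

\begin{proof}
For $A\subset H$, let $C(A,\rho)$ be the complex of smooth singular chains of $\Hy^n$ with coefficients in the real vector space spanned by the Borel maps $\Hy^n\to A$. On each simplex we identify two maps that agree on its $\rho$-neighbourhood. We claim that reduced cycles of degree $<n$ in $C(A,\rho)$ bound in $C(A,\rho-1)$.

Take a locally finite partition of $\Hy^n$ into cells $Q_i\ni x_i$ of diameter $<1/2$, and let $B_i$ be the closed ball of radius $\rho-1/2$ around $x_i$. Consider the intermediate complex in which two maps are identified on a simplex if they agree on each $Q_i$ for which $B_i$ meets the simplex. Here we may take the maps to be equal to a fixed constant outside finitely many cells.

The span of these maps is a restricted tensor product over the cells. Split each factor into the line of the constant map and the part of total mass zero. The complex becomes a direct sum over finite sets $I$ of cells. For $I=\emptyset$ the summand has the homology of a point. Otherwise it has the homology of the pair $(\Hy^n,\Hy^n\smallsetminus\bigcap_{i\in I}B_i)$, which vanishes below degree $n$ by convexity. This proves the claim.

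Triangulate $Z$ with simplices of diameter $\le\delta$, and lift to $\Hy^n\times H$. By the claim and induction on skeleta, there is an equivariant augmented chain map from the $n$-skeleton to $C(H,R+1)$. It sends each simplex to a chain of maps with values in the $H$-coordinates of its vertices. Apply it to a cycle representing $c$.

For a ball $B(x,R)$, the terms with a given restriction to this ball form a cycle relative to the complement of $B(x,1)$. Their local degree at $x$ defines the mass of that restriction. These masses form a state.

Smoothing the maps and taking graphs gives an equivariant chain map into the contractible space $\Hy^n\times Y$. All such maps induce the same map on homology, as long as they are defined one degree higher. To cover degree $n$, note that the image of the boundary of an $(n+1)$-simplex is a cycle there, and so bounds. Hence the state has class $c$.
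\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
Let $c\in W$, and apply Lemma~\ref{lem:frag} with $R\gg N$ and $\delta\ll w$. We add walls to this state by a signed local rule.

Given the frame $\alpha$, call two walls \emph{paired} if they have the same colour, are at distance between $1$ and $D$, and satisfy $h_{a_1}+h_{a_2}\le b+3$ at the value of $\alpha$ at the midpoint of their common perpendicular. For a finite set $U$ of walls, give the event that all of them are absent the mass $1$ if $U$ contains no pair, and $0$ otherwise. This defines compatible signed measures of total mass one. On their support, no two paired walls are absent, and every present wall is paired. Thus $E_\theta$ vanishes near the frame.

We obtain a state $\sigma_1$ of class $c$, carried by legal patterns with frames inside $\Omega(\theta)$. By compactness of $Z$, the state $\sigma_0+\epsilon\sigma_1$ is still $N$-good for small $\epsilon$. By Proposition~\ref{prop:class}, $c_0+\epsilon c$ is a positive combination of fundamental classes. Apply this to the elements of a basis of $W$ and to their negatives.
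\end{proof}

\subsection{Regulators}\label{sec:reg}

Let $n=2m-1$. The even Clifford algebra of $f$ is central simple over $L$, and $\Delta$ acts on it by left multiplication. This induces
\[
H_n(\Delta;\Q)\to H_n(\GL(L);\Q)\to K_n(L)\otimes\Q\to K_n(L)^-,
\]
where the middle map is the quotient by decomposable classes. The map $\gamma$ is a fixed nonzero rational multiple of this composite.

The functional $r_v\circ\gamma$ is given by a continuous cohomology class $\beta_v$ of $\G(K_v)$. Up to a rational factor, $\beta_v$ is the difference of the pullbacks of the Borel class by the two half-spin representations. For $v=\mathrm{id}$ it is the volume class \cite{Gon}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that $\gamma$ maps $W$ onto $K_n(L)^-\otimes\R$. By Borel's theorem it suffices to prove that the classes $\beta_v$, $v\in\Sigma$, are linearly independent in $H^n(Z;\R)$.

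Let $\mathfrak h$ be the Lie algebra of $H$. The invariant forms on $\Hy^n\times H$ have cohomology $H^*(S^n)\otimes H^*(\mathfrak h)$. This algebra injects into $H^*(Z;\R)$, because it satisfies Poincar\'e duality and its top class survives. By the K\"unneth formula, it remains to see that each $\beta_v$ is nonzero in the cohomology of the Lie algebra of $\G(K_v)$.

In Lie algebra cohomology, the Borel class is the real or imaginary part of the transgression of $\mathrm{ch}_m$, whichever vanishes on the unitary algebra. The difference of the half-spin characters is
\[
\prod_{i=1}^m\big(e^{x_i/2}-e^{-x_i/2}\big)=x_1\cdots x_m+\cdots .
\]
So $\beta_v$ is the corresponding part of the transgressed Pfaffian, which is a nonzero class in $H^n(\mathfrak{so}(2m,\C))$. At a complex place both parts are nonzero. Normalized to be real on the compact form, the Pfaffian is purely imaginary on a real form of negative determinant. Hence $\beta_v\ne0$ for all $v\in\Sigma$.

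For $v\neq\mathrm{id}$ the class $\beta_v$ is represented by a form that vanishes on the leaves of $Z$. So $r_v(\gamma(c_0))=0$, while $r_{\mathrm{id}}(\gamma(c_0))>0$. By Theorem~\ref{thm:homology}, finitely many classes $\gamma(M_i)$ span a cone containing a neighbourhood of $\gamma(c_0)$. These classes are rational, so they span $K_n(L)^-$, and each rational point of the cone is a nonnegative rational combination of them. This proves (1) and (2).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.
\bibitem{AGM} I. Agol, D. Groves and J. Manning, \emph{An alternate proof of Wise's malnormal special quotient theorem}, Forum Math. Pi \textbf{4} (2016), e1.
\bibitem{BH} M. Bj\"orklund and T. Hartnick, \emph{Approximate lattices}, Duke Math. J. \textbf{167} (2018), 2903--2964.
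\bibitem{Bor74} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974), 235--272.
\bibitem{Bor77} A. Borel, \emph{Cohomologie de $\mathrm{SL}_n$ et valeurs de fonctions z\^eta aux points entiers}, Ann. Scuola Norm. Sup. Pisa \textbf{4} (1977), 613--636.
\bibitem{Bow} L. Bowen, \emph{Free groups in lattices}, Geom. Topol. \textbf{13} (2009), 3021--3054.
\bibitem{Caf} L. Caffarelli, \emph{Boundary regularity of maps with convex potentials}, Comm. Pure Appl. Math. \textbf{45} (1992), 1141--1151.
\bibitem{EM} V. Emery and O. Mila, \emph{Hyperbolic manifolds and pseudo-arithmeticity}, arXiv:1810.12837.
\bibitem{Gon} A. Goncharov, \emph{Volumes of hyperbolic manifolds and mixed Tate motives}, J. Amer. Math. Soc. \textbf{12} (1999), 569--618.
\bibitem{GPS} M. Gromov and I. Piatetski-Shapiro, \emph{Non-arithmetic groups in Lobachevsky spaces}, Publ. Math. IH\'ES \textbf{66} (1987), 93--103.
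\bibitem{KM} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012), 1127--1190.
\bibitem{Kol} A. Kolpakov, \emph{Non-pseudo-arithmetic hyperbolic $4$-manifolds}, arXiv:2611.05795.
\bibitem{Kue} T. Kuessner, \emph{Locally symmetric spaces and $K$-theory of number fields}, arXiv:0904.0919.
\bibitem{LM} Y. Liu and V. Markovic, \emph{Homology of curves and surfaces in closed hyperbolic $3$-manifolds}, Duke Math. J. \textbf{164} (2015), 2723--2808.
\bibitem{NY} W. Neumann and J. Yang, \emph{Bloch invariants of hyperbolic $3$-manifolds}, Duke Math. J. \textbf{96} (1999), 29--59.
\bibitem{RS} D. Ruelle and D. Sullivan, \emph{Currents, flows and diffeomorphisms}, Topology \textbf{14} (1975), 319--327.
\bibitem{Thu} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974), 304--307.
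\bibitem{Wise} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. \textbf{209}, Princeton University Press, 2021.
\end{thebibliography}

\end{document}
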